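\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{ntn}[thm]{Notation}

\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\Rpi}{\mathbf{R}\pi_*}

\begin{document}

\title[$F$-rational complete intersections]{$F$-rational complete intersections have rational singularities}
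\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the perfection of the space of arcs to show that the higher direct images of the structure sheaf and of the canonical sheaf vanish on every resolution of an $F$-finite $F$-rational complete intersection. There is no restriction on the dimension or on the characteristic. The same method shows that a complete intersection of prime characteristic which admits a resolution has rational singularities if and only if it has canonical singularities.
\end{abstract}

\maketitle

\section{Introduction}

\emph{All rings in this paper have prime characteristic $p$, and $q$ stands for a power of $p$. A chart is a domain $A=R/\bu R$, where $R$ is an $F$-finite regular ring with a $p$-basis $x_1,\dots,x_n$ and $\bu=(u_1,\dots,u_c)$ is a regular sequence. We put $u=u_1\cdots u_c$. An lci scheme is an integral Noetherian scheme covered by spectra of charts.}
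This includes all local complete intersection varieties over perfect fields, and all complete local complete intersection domains with $F$-finite residue field. A \emph{resolution} is a proper birational morphism $\pi:Y\to X$ with $Y$ regular and integral.

A local chart $(A,\mathfrak m)$ is $F$-rational precisely when $H^{\dim A}_{\mathfrak m}(A)$ has no nonzero proper submodule stable under Frobenius (cf.~Theorem 2.6 in \cite{Smith}). M.~Katzman described these submodules in terms of ideals of $R$ in \cite{Katzman}, which makes the condition explicit. Its geometric meaning comes from K.~Smith's theorem \cite{Smith} that $F$-rational rings are pseudo-rational, so that $\pi_*\omega_Y=\omega_X$ for every resolution of $X=\Spec A$. In characteristic zero one passes from this equality to the vanishing of $R^i\pi_*\cO_Y$ for $i>0$ by the Grauert--Riemenschneider theorem. That theorem is false in characteristic $p$, and there the passage has remained an open problem, even for hypersurfaces.

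The case of regular $X$ is a theorem of A.~Chatzistamatiou and K.~R\"ulling \cite{CR1,CR2}. Recently J.~Baudin, T.~Kawakami and L.~R\"osler \cite{BKR} asked whether Cohen--Macaulay klt singularities satisfy Grauert--Riemenschneider vanishing. They proved that they do in dimension three, and that $R^1\pi_*\omega_Y=0$ in every dimension. (A general answer had been claimed in the preprint \cite{Kovacs}. The later paper \cite{BKR} treats the problem as open, and we do not use \cite{Kovacs}.) Some hypothesis is needed, since terminal singularities in characteristic $p$ need not be Cohen--Macaulay \cite{Totaro}.

Our purpose is to solve the problem for complete intersections. We show in Theorem \ref{thm:Frational} that
$$\Rpi\cO_Y=\cO_X \qquad\text{and}\qquad \Rpi\omega_Y=\omega_X$$
for every proper birational morphism $\pi:Y\to X$ between $F$-rational lci schemes, and in particular for every resolution of an $F$-rational lci scheme. In section \ref{sec:canonical} we extend this to resolutions of lci schemes with canonical singularities (Theorem \ref{thm:canonical}). This is the characteristic $p$ form of R.~Elkik's theorem \cite{Elkik} for complete intersections. We say nothing about the existence of resolutions, nor about strongly $F$-regular rings which are not complete intersections.

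The proof uses no vanishing theorem of Kodaira type. Passing to the perfection of $Y$ would destroy the cohomology classes on which Frobenius is nilpotent. We show in section \ref{sec:structure} that the perfection of the \emph{arc space} retains them, provided that one remembers the infinitesimal translations of arcs. We show in section \ref{sec:discs} that a family of arcs over a perfect base behaves, on cohomology, as if it lifted to any blow-up. Together these facts factor the identity of $H^i(Y,\cO_Y)$ through $H^i(X,\cO_X)$.

The link between singularities of complete intersections and the dimensions of their jet schemes is due to M.~Musta\c t\u a \cite{Mustata}. Our estimates in sections \ref{sec:prelim} and \ref{sec:canonical} are $F$-finite versions of arguments in \cite{EMY,IR,Zhu}. Theorem \ref{thm:diagonal} is modelled on the Tate diagonal (cf.~\cite{NS}), and the operator $\delta$ in it is the one used to define support varieties in \cite{SFB}. Lemma \ref{lem:valuation} is a form of the acyclicity of the disc studied in \cite{vdP}.

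\section{Preliminaries: jets}\label{sec:prelim}

For a ring $S$ let $J_mS$ be the ring representing $B\mapsto \Hom(S,B[t]/(t^{m+1}))$. We write $\sum_j h^{(j)}t^j$ for the universal image of $h\in S$, and we grade $J_mS$ by giving $h^{(j)}$ \emph{weight} $j$. The construction commutes with localization. Since $R$ has a $p$-basis it is formally \'etale over $\Fp[x_1,\dots,x_n]$, and so
$$J_mR=R[x_i^{(j)} \mid 1\le j\le m],\qquad J_mA=J_mR/(u_s^{(j)}\mid j\le m).$$
Here $R$ is embedded by $h\mapsto h^{(0)}$, and the $x_i^{(j)}$ with $0\le j\le m$ form a $p$-basis of $J_mR$.

\begin{defi}\label{def:controlled}
Let $g\in R$ have nonzero image in $A$. We call $(A,g)$ \emph{controlled} if there is a $\kappa>0$ with the following property. Whenever $0\le \ell\le m+1$, every prime $\mathfrak p\subset J_mR$ which contains $u_s^{(j)}$ for all $s$ and all $j\le m$, and contains $g^{(j)}$ for all $j<\ell$, satisfies
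$$\height\mathfrak p\ge c(m+1)+\ell/\kappa .$$
\end{defi}

If $(A,g)$ is controlled, the case $\ell=0$ shows that the Koszul complex on the $u_s^{(j)}$ resolves $J_mA$. In particular $J_mA$ is Cohen--Macaulay. The general case then shows that the ideal $(g^{(0)},\dots,g^{(\ell-1)})J_mA$ has grade at least $\ell/\kappa$.

\begin{ntn}
Let $L$ be an $F$-finite field with $p$-basis $y_1,\dots,y_r$. We let $\partial_\lambda=\partial/\partial y_\lambda$ act on $L[[t]]$ coefficientwise. For a homomorphism $\gamma:R\to L[[t]]$ we write $\partial_\lambda\gamma(x)$ for the vector $(\partial_\lambda\gamma(x_i))_i\in L[[t]]^n$. We write $e(\gamma)$ for the least $t$-adic order of a determinant formed by $n$ of these vectors.

A prime $\mathfrak q\subset J_MR$ with residue field $L$ gives an $M$-jet of $R$ over $L$. We denote by $\gamma_{\mathfrak q}:R\to L[[t]]$ its unique lift in which each $x_i$ goes to a polynomial of degree at most $M$.

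Finally, every $h\in R$ is uniquely of the form $\sum_\beta h_\beta^q x^\beta$ with $0\le\beta_i<q$, and we put $\Phi_q(h)=h_{(q-1,\dots,q-1)}$. The ideal $\Phi_q(hR)$ is generated by the $h_\beta$. It is the unit ideal if and only if $h\notin\mathfrak m^{[q]}$ for every maximal ideal $\mathfrak m$.
\end{ntn}

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[(a)] If $\Phi_q(hR)=R$, then $\ord\gamma(h)\le (q-1)e(\gamma)$.
\item[(b)] The vectors $\partial_\lambda\gamma_{\mathfrak q}(x)$ span an $L$-subspace of codimension at most $\height\mathfrak q$ in $(L[t]/(t^{M+1}))^n$.
\item[(c)] Let $T$ be a free $L[[t]]$-module of rank $d$. If some elements of $T$ span an $L$-subspace of codimension at most $N$ in $T/t^kT$, where $k>N$, then $d$ of them have a determinant of order at most $N$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We may assume that $e=e(\gamma)$ is finite and is attained by $\partial_1,\dots,\partial_n$. Then both $(y_1,\dots,y_r,t)$ and $(\gamma(x_1),\dots,\gamma(x_n),y_{n+1},\dots,y_r,t)$ are $p$-bases of $L((t))$. Put
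\begin{align*}
\eta_0&=d\log y_1\wedge\dots\wedge d\log y_r\wedge d\log t,\\
\eta_1&=d\gamma(x_1)\wedge\dots\wedge d\gamma(x_n)\wedge d\log y_{n+1}\wedge\dots\wedge d\log y_r\wedge d\log t .
\end{align*}
Then $\eta_1=\Delta\eta_0$ with $\ord\Delta=e$. Let $C$ be the $(\log_p q)$-th iterate of the Cartier operator on top forms. The second $p$-basis gives $C(\gamma(h')\eta_1)=\gamma(\Phi_q h')\eta_1$ for $h'\in R$. The first gives $C(w\eta_0)=w'\eta_0$ with $\ord w'\ge(\ord w)/q$. Choose $h'\in hR$ with $\Phi_q(h')=1$. We obtain $e\ge(\ord\gamma(h')+e)/q$, and (a) follows.

(b) The differentials $dx_i^{(j)}$ span $\Omega_L$, so the subspace has dimension $r=\dim_L\Omega_L$. The conormal sequence of $\mathfrak q$ gives $r\ge n(M+1)-\height\mathfrak q$.

(c) Let $Q$ be the quotient of $T$ by the given elements. Then $Q/t^kQ$ has length at most $N<k$, so $t^kQ=0$ by Nakayama's lemma. The length of $Q$ is the least order of a maximal minor.
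\end{proof}

\begin{prop}\label{prop:Frational}
Let $Y$ be an $F$-rational lci scheme, for example a regular one, and let $g$ be a nonzero function on $Y$. Then $Y$ is covered by charts $A$ for which $(A,g)$ is controlled.
\end{prop}

\begin{proof}
An $F$-finite Gorenstein $F$-rational ring is strongly $F$-regular \cite{HH89,HH94}. By Glassbrenner's criterion \cite{Glassbrenner}, each point lies in a chart in which $h=gu^{q-1}$ satisfies $\Phi_q(hR)=R$ for some $q>1$.

Let $\mathfrak p$ be as in Definition \ref{def:controlled}, and let $N$ be its height. Take $M\ge\max(m,N)$ and $\mathfrak q=\mathfrak pJ_MR$, which is a prime of height $N$. Parts (b) and (c) of Lemma \ref{lem:basic} give $e(\gamma_{\mathfrak q})\le N$. Part (a) now gives
$$(q-1)c(m+1)+\ell\le\ord\gamma_{\mathfrak q}(h)\le(q-1)N ,$$
so we may take $\kappa=q-1$.
\end{proof}

\section{The module structure of perfect arc rings of complete intersections}\label{sec:structure}

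For a ring $S$ let $S^\sharp$ be the perfection (the direct limit along Frobenius) of $\varinjlim_m J_mS$. It represents $B\mapsto\Hom(S,B[[t]])$ on perfect rings, and it is graded by the nonnegative elements of $\mathbb Z[1/p]$. For a perfect ring $B$ write $B\langle a_1,\dots,a_k\rangle$ for the $(a_1,\dots,a_k)$-adic completion of $B[a_1^{1/p^\infty},\dots,a_k^{1/p^\infty}]$. The translation $\gamma(t)\mapsto\gamma(t+a)$ of arcs is represented by
\begin{equation}\label{eq:tau}
\tau:S^\sharp\to S^\sharp\langle a\rangle,\qquad \tau(h^{(j)})=\sum_{r\ge0}\binom{j+r}{j}h^{(j+r)}a^r .
\end{equation}
Modulo the ideal $(a)$, this is an action of the additive group scheme
$$G=\Spec\Fp[a^{1/p^\infty}]/(a).$$
The map $S\to S^\sharp$, $h\mapsto h^{(0)}$, takes its values in the invariants.

\begin{defi}
For a $G$-module $M$ let $\delta:M\to M$ be the coefficient of $a^{1/p}$ in the coaction. Then $\delta^p=0$, so $M$ is a module over $\Lambda=\Fp[\delta]/(\delta^p)$. We call $M$ \emph{graded} if it has a $\mathbb Z[1/p]$-grading for which the coaction is homogeneous when $a$ has weight $-1$. In that case we define the complex
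$$\cT(M)=\big(M_0\xrightarrow{\ \delta\ }M_{1/p}\xrightarrow{\delta^{p-1}}M_1\xrightarrow{\ \delta\ }M_{1+1/p}\xrightarrow{\delta^{p-1}}M_2\to\cdots\big),$$
starting in degree $0$. We extend $\cT$ to bounded complexes by totalization.
\end{defi}

The functor $\cT$ is exact, and $\cT(M)$ is the weight zero summand of $\mathbf R\Hom_\Lambda(\Fp,M)$. Restriction from $G$ to $\Lambda$, followed by projection, therefore gives a natural map
\begin{equation}\label{eq:restriction}
\RG(G,M)\to\cT(M).
\end{equation}
If $M$ is a trivial module of weight zero then $\cT(M)=M$, and the composite $M\to\RG(G,M)\to\cT(M)$ is the identity.

We first work at a finite level $q>1$. The group $\alpha_q=\Spec\Fp[a]/(a^q)$ acts on $J_{q-1}S$ by translation, and
$$\iota:S\to J_{q-1}S,\qquad \iota(h)=(h^{(0)})^q,$$
takes its values in the invariants. On an $\alpha_q$-module we let $\delta$ be the coefficient of $a^{q/p}$. We call the module \emph{free} if it is free over $\Lambda$.

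Let $\widehat H^*$ denote the cohomology of the two-sided periodic complex with differentials $\delta$ and $\delta^{p-1}$. A module $M$ is free if and only if $\widehat H^*(M)=0$. Thus free modules are closed under summands and direct limits, and if two terms of a short exact sequence are free then so is the third. Moreover, if $M$ is free then so is $M\otimes M'$ for any $M'$, because $M'$ has a finite filtration with trivial quotients. A map of bounded complexes is a \emph{stable isomorphism} if it induces an isomorphism on $\widehat H^*$.

\begin{lem}\label{lem:regular}
The map $\iota:R\to J_{q-1}R$ is injective with free cokernel.
\end{lem}

\begin{proof}
Assume first that $R=\Fp[x]$. Then $J_{q-1}R=\Sym V$, where $V$ is the dual of $E=\Fp[t]/(t^q)$.

We claim that $\bigwedge^jV$ is free for $0<j<q$. It is enough to prove this for its dual $\bigwedge^jE$, which is the image of the antisymmetrizer on $E^{\otimes j}$. This image is an equivariant module over the Artinian local ring $\Gamma$ of symmetric tensors in $E^{\otimes j}$.

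Multiplication $E^{\otimes j}\to E$ restricts to an equivariant map $\Gamma\to E$ with nilpotent kernel. Let $p^s$ be the exact power of $p$ dividing $j$. The $p^s$-th elementary symmetric function maps to $\binom{j}{p^s}t^{p^s}$, whose coefficient is nonzero. Hence the image of $\Gamma$ contains $w=t^{q/p}$.

Filter $\bigwedge^jE$ by the powers of the kernel. On each quotient we have $w^p=0$ and $\delta w-w\delta=1$. These relations and $\delta^p=0$ define the algebra of $p\times p$ matrices over $\Fp$, all of whose modules are free over $\Lambda$. This proves the claim.

For $m>0$ consider the exact Koszul complex
$$0\to\textstyle\bigwedge^qV\otimes\Sym^{m-q}V\to\dots\to V\otimes\Sym^{m-1}V\to\Sym^mV\to0 .$$
Its inner terms are free and $\bigwedge^qV$ is trivial. So $\widehat H^i(\Sym^mV)\cong\widehat H^{i+q-1}(\Sym^{m-q}V)$. By induction $\Sym^mV$ is free if $q\nmid m$, and each $\widehat H^i(\Sym^mV)$ is one-dimensional if $q\mid m$. In the second case $(x^{(0)})^m$ spans a trivial summand, split off by evaluation at the constant jet $1$. The complement of this summand has $\widehat H^*=0$, so it is free. This settles the case $R=\Fp[x]$.

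The case $R_0=\Fp[x_1,\dots,x_n]$ follows by taking tensor products. Let $Q$ be the cokernel in this case. It is also free as an $R_0$-module. For general $R$ we have $J_{q-1}R=R\otimes_{R_0}J_{q-1}R_0$ via $\iota$, since both sides are free $R$-modules on the same monomials. So $\iota$ is injective with cokernel $R\otimes_{R_0}Q$. A finite projective resolution of $R$ over $R_0$ gives a finite resolution of this cokernel by summands of direct sums of copies of $Q$. Hence the cokernel is free.
\end{proof}

\begin{thm}\label{thm:diagonal}
Let $(A,g)$ be controlled, with constant $\kappa$.
\begin{enumerate}
\item[(a)] The map $A\to A^\sharp$ is injective, and its cokernel is free over $\Lambda$.
\item[(b)] The map $A\to\cT(A^\sharp)$ is a quasi-isomorphism.
\item[(c)] $H^i_{(g^{(0)},\dots,g^{(\ell-1)})}(A^\sharp)=0$ for all $i<\ell/\kappa$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) We first show that $\iota:A\to J_{q-1}A$ is a stable isomorphism. Put $N=J_{q-1}R$ and $P=J_{q-1}\Fp[z_1,\dots,z_c]$, and map $P$ to $N$ by $z_s^{(j)}\mapsto u_s^{(j)}$. For an equivariant $P$-module $M$ let
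$$K(M)=N\otimes\textstyle\bigwedge^\bullet(V^{\oplus c})\otimes M$$
be the Koszul complex on the elements $u_s^{(j)}\otimes1-1\otimes z_s^{(j)}$. This is a bounded equivariant complex which computes $N\otimes^{\mathbf L}_PM$, and its terms are free if $M$ is free.

Let $\overline P=P/(\iota(z_1),\dots,\iota(z_c))$. Lemma \ref{lem:regular}, applied to each term of the Koszul complexes on $\mathbf z$ and $\iota(\mathbf z)$, shows that $\Fp\to\overline P$ is a stable isomorphism. So the augmentation ideal of $\overline P$ is free, and $K(\overline P)\to K(\Fp)$ is a stable isomorphism. Now consider
$$A\simeq\Kos(\bu;R)\longrightarrow\Kos(\iota(\bu);N)\simeq K(\overline P)\longrightarrow K(\Fp)\simeq J_{q-1}A .$$
The first arrow is a stable isomorphism by Lemma \ref{lem:regular}. The last identification holds because $(A,g)$ is controlled. The composite is $\iota$, as one sees on $H_0$.

Following $\iota$ by restriction to constant jets gives the $q$-th power map of the domain $A$. So $\iota$ is injective, and its cokernel is free.

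Finally, $A^\sharp=\varinjlim_qJ_{q-1}A$, where an element $z$ at level $q$ represents $z^{1/q}$. Under this identification $\iota$ becomes $h\mapsto h^{(0)}$, and the operators $\delta$ correspond. So (a) follows by passing to the limit.

(b) The cokernel $M$ in (a) is free, so $\cT(M)$ has no cohomology in positive degrees. Also $H^0\cT(M)=\delta^{p-1}M_{-(p-1)/p}$, which is zero because $M$ has no negative weights.

(c) The statement holds for each $J_{q-1}A$ with $q\ge\ell$, and it passes to the direct limit.
\end{proof}

\section{Blowing up discs over perfect rings}\label{sec:discs}

\begin{defi}
Let $\mathcal D$ be the following category. An object is a perfect ring $B$ which is complete and separated for the adic topology of a finitely generated ideal $\mathfrak a$. We allow $\mathfrak a=0$. A morphism $B\to B'$ is a pair $(\varphi,b)$, where $\varphi$ is a continuous homomorphism and $b\in B'$ is topologically nilpotent. It induces
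$$B[[t]]\to B'[[t]],\qquad \textstyle\sum c_jt^j\mapsto\sum\varphi(c_j)(t+b)^j,$$
and morphisms are composed accordingly. We bound all cardinalities by a sufficiently large strong limit cardinal.
\end{defi}

Call a power series or a polynomial \emph{primitive} if its coefficients generate the unit ideal. Call an ideal \emph{admissible} if it is finitely generated and contains a primitive element. Primitive elements of $B[[t]]$ are nonzerodivisors. They are preserved by products and by the maps above, as one checks modulo maximal ideals. So
$$Z(B)=\varprojlim_I\Bl_I\Spec B[[t]]\qquad(I\text{ admissible})$$
is a locally ringed space which depends functorially on $B\in\mathcal D$. Let $\mathcal P(B)$ be the complex of global sections of the Godement resolution of its structure sheaf. Then $\mathcal P$ is a functor on $\mathcal D$, and $H^i\mathcal P(B)=\varinjlim_IH^i(\Bl_I,\cO)$.

For an arbitrary ring $B$ we define $\mathcal P_0(B)$ in the same way, using $B[t]$ in place of $B[[t]]$. Let $\mathcal Q(B)$ be the cone of $B[[t]]\to\mathcal P(B)$, and let $\mathcal Q_0(B)$ be the cone of $B[t]\to\mathcal P_0(B)$. The cohomology of $\mathcal Q_0$ commutes with direct limits of rings, since Rees algebras and \v Cech complexes do.

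We shall use the theorem of Raynaud and Gruson (Tag 081T in \cite{Stacks}): a proper morphism to an affine scheme which is an isomorphism over $D(h)$ is dominated by the blow-up of a finitely generated ideal containing a power of $h$.

\begin{lem}\label{lem:valuation}
If $V$ is a valuation ring with algebraically closed fraction field $K$, then $\mathcal Q_0(V)$ is acyclic.
\end{lem}

\begin{proof}
Let $I=(h_0,\dots,h_r)\subset V[t]$ be admissible. The graph of $(h_0:\dots:h_r)$ is a stable map $\mathbb P^1_K\to\mathbb P^1_K\times\mathbb P^r_K$. The stack of stable maps is proper over $\mathbb Z$ \cite{AO}, and $K$ is algebraically closed. So the graph extends to a stable map $W\to\mathbb P^1_V\times\mathbb P^r_V$ of genus zero. The scheme $W$ is flat over $V$ with integral generic fibre, so it is integral.

Let $\sigma:W\to\mathbb P^1_V$ be the first projection. Each geometric fibre of $W$ over $V$ is a tree of rational curves, and $\sigma$ maps one component isomorphically and contracts the others. By base change and Nakayama's lemma, $\mathbf R\sigma_*\cO_W=\cO$. In particular $\sigma$ is an isomorphism wherever it is finite, and this includes a neighbourhood of the generic point of the closed fibre of $\mathbb P^1_V$.

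Put $W_0=\sigma^{-1}(\mathbb A^1_V)$. Then $W_0\to\mathbb A^1_V$ is an isomorphism over $D(h)$ for some primitive $h$, so it is dominated by an admissible blow-up. On the other hand $W_0$ maps to $\Bl_I$, which is the closure of the graph in $\mathbb A^1_V\times\mathbb P^r_V$. Hence $\RG(\Bl_I,\cO)\to\mathcal P_0(V)$ factors through $\RG(W_0,\cO)=V[t]$, compatibly with the maps from $V[t]$.
\end{proof}

A map of rings $B\to C$ is an \emph{arc-cover} if every map from $B$ to a valuation ring of rank at most one extends to $C$ after an extension of the valuation ring. For an arc-cover of perfect rings, the complex $0\to B\to C\to C\otimes_BC\to\cdots$ is exact (cf.~Theorem 5.16 in \cite{BM} and Proposition 8.10 in \cite{BS}).

\begin{defi}
A morphism $(\varphi,b):B\to B'$ in $\mathcal D$ is a \emph{cover} if $B'$ has the $\mathfrak aB'$-adic topology, and $\varphi$ has the extension property above for those maps from $B$ to complete valuation rings of rank at most one which send $\mathfrak a$ into the maximal ideal.
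\end{defi}

Every cover is isomorphic to one with $b=0$. The pushout of such a cover along any morphism is given by the completed tensor product, and it is again a cover. Composites of covers are covers. So $\mathcal D^{\rm op}$ is a site.

\begin{lem}\label{lem:site}
\begin{enumerate}
\item[(a)] The functor $B\mapsto B[[t]]$ is a sheaf, and its higher cohomology vanishes on every object.
\item[(b)] Every class $\xi\in H^i\mathcal Q(B)$ vanishes on some cover of $B$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $B\to B'$ be a cover and let $\mathfrak a=(a_1,\dots,a_k)$. Then $B\to B'\times\prod_iB[1/a_i]$ is an arc-cover. Apply derived $\mathfrak a$-completion to the resulting exact complex. The factors in which some $a_i$ is inverted disappear. For perfect rings, derived completion agrees with ordinary completion and gives a perfect ring. (For one element this holds because the torsion is bounded. In general, iterate and use Tag 0G3I in \cite{Stacks}.) So $0\to B\to B'\to B'\widehat\otimes_BB'\to\cdots$ is exact, and it stays exact after adjoining the power series variable $t$. Now (a) follows from Cartan's criterion.

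(b) Let $\xi$ come from $\Bl_I$, and let $h=\sum c_jt^j\in I$ be primitive, with $(c_0,\dots,c_r)=B$. Let $B_s$ be the completion of $B[1/c_s]$ at $\mathfrak a+(c_0,\dots,c_{s-1})$, given the $\mathfrak a$-adic topology. Then $B\to\prod_{s\le r}B_s$ is a cover: given a map to a complete valuation ring, take the least $s$ for which $c_s$ becomes a unit.

We may treat each factor separately. By Weierstrass preparation we may therefore assume that $I$ contains a monic polynomial $f$ such that $B[t]/(f^k)\to B[[t]]/(f^k)$ is an isomorphism for all $k$. Then $I=I_0B[[t]]$ for a finitely generated ideal $I_0\subset B[t]$ containing $f$.

Since $f$ is a nonzerodivisor in both rings, $M\otimes^{\mathbf L}_{B[t]}B[[t]]=M$ for every $f$-power torsion module $M$. Taking $M=B[t]/I_0^k$ shows that $I_0^k\otimes^{\mathbf L}B[[t]]=I^k$. Hence $\RG(\Bl_I,\cO)=\RG(\Bl_{I_0},\cO)\otimes^{\mathbf L}B[[t]]$. The cone of $B[t]\to\RG(\Bl_{I_0},\cO)$ has $f$-power torsion cohomology, so this base change leaves it unchanged. Thus $\xi$ comes from a class $\xi_0\in H^i\mathcal Q_0(B)$.

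For each valuation of $B$ which is nonnegative on $B$, choose an extension to the algebraic closure of its field. Let $C$ be the product of the resulting valuation rings. Then $C$ is a perfect arc-cover of $B$. Its local rings are localizations of ultraproducts of the factors, so they are valuation rings with algebraically closed fraction fields.

By Lemma \ref{lem:valuation}, $\xi_0$ vanishes at every local ring of $C$. So it vanishes over $C'=\prod_jC[1/f_j]$ for finitely many $f_j$ generating the unit ideal. The $\mathfrak a$-adic completion of $C'$ is a cover of $B$ on which $\xi$ vanishes.
\end{proof}

\begin{thm}\label{thm:retraction}
There are a functor $\mathcal I$ from $\mathcal D$ to complexes in nonnegative degrees and a natural map $\mathcal P\to\mathcal I$ such that the composite $B[[t]]\to\mathcal P(B)\to\mathcal I(B)$ is a quasi-isomorphism for every $B$.
\end{thm}

\begin{proof}
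Let $\mathcal I$ be an injective resolution of the sheaf $B\mapsto B[[t]]$. By Lemma \ref{lem:site}(a), each map $B[[t]]\to\mathcal I(B)$ is a quasi-isomorphism. By Lemma \ref{lem:site}(b), the sheafification of $\mathcal P$ is another resolution of the same sheaf. It therefore maps to $\mathcal I$ compatibly with the augmentations.
\end{proof}

\section{The $F$-rational case}\label{sec:Frational}

\begin{thm}\label{thm:main}
Let $X=\Spec A$, with $(A,g)$ controlled. Let $Y$ be an integral scheme, and let $\pi:Y\to X$ be a proper morphism which is an isomorphism over $D(g)$. Assume that $Y$ is covered by charts $A'$ for which $(A',g)$ is controlled. Then $A\to\RG(Y,\cO_Y)$ is a quasi-isomorphism.
\end{thm}

\begin{proof}
Fix $i\ge0$. Choose finitely many such charts $Y_1,\dots,Y_r$ covering $Y$, a constant $\kappa$ which works for these and for $A$, and an integer $\ell\ge\kappa(i+2)$.

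Let $\sigma$ be a nonempty subset of $\{1,\dots,r\}\times\{0,\dots,\ell-1\}$. Let $Y_\sigma$ be the intersection of the $Y_\lambda$, and $g_\sigma$ the product of the $g^{(j)}$, over all $(\lambda,j)\in\sigma$. Put
$$B_\sigma=A^\sharp[1/g_\sigma],\qquad B'_\sigma=\cO(Y_\sigma)^\sharp[1/g_\sigma].$$
The map $\tau$ of (\ref{eq:tau}) extends to these rings, because $\tau(g^{(j)})\equiv g^{(j)}$ modulo $a$. So their alternating \v Cech complexes $C$ and $C'$ are complexes of graded $G$-modules, and there is a map $C\to C'$. They compute the cohomology of the open sets of the perfect arc spaces of $X$ and $Y$ on which $g$ has order less than $\ell$. The \v Cech complex of the rings $\cO(Y_\sigma)$ computes $\RG(Y,\cO_Y)$, and it maps to $C'$ by $h\mapsto h^{(0)}$.

\medskip
\noindent\emph{Step 1. The maps $H^i(X,\cO_X)\to H^i\cT(C)$ and $H^i(Y,\cO_Y)\to H^i\cT(C')$ are isomorphisms.}

The rings $\cO(U)^\sharp$, for affine open sets $U\subseteq Y$, form a quasi-coherent sheaf $\cO^\sharp$ on which $\delta$ is $\cO_Y$-linear. Let $\mathcal C$ be the \v Cech complex of $\cO^\sharp$ with respect to $g^{(0)},\dots,g^{(\ell-1)}$, so that $\cT(C')$ computes $\RG(Y,\cT(\mathcal C))$. By Theorem \ref{thm:diagonal}(c), the cone of $\cO^\sharp\to\mathcal C$ has cohomology only in degrees at least $i+1$. The functors $\cT$ and $\RG(Y,-)$ preserve this bound. Also $\cO_Y\to\cT(\cO^\sharp)$ is a quasi-isomorphism by Theorem \ref{Theorem: dummy}. This proves the claim for $Y$, and the same argument applies to $X$.

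\medskip
\noindent\emph{Step 2. We construct a map $\theta:\RG(Y,\cO_Y)\to\cT(C)$.}

Let $B$ be one of the rings $B_\sigma$ or $B'_\sigma$, and put $B_k=B\langle a_1,\dots,a_k\rangle$, with the $(a_1,\dots,a_k)$-adic topology. The formal group with coordinate ring $\Fp\langle a\rangle$ acts on pairs consisting of an arc and a point of the disc by
$$a\cdot(\gamma,t)=(\gamma(\,\cdot+a),\,t-a).$$
The nerve of this action is a cosimplicial ring $B_\bullet[[t]]$. Each of its structure maps is induced by a morphism of $\mathcal D$.

The value $\gamma(t)$ is invariant under the action. So the universal arc gives maps $\gamma_k:\Spec B_k[[t]]\to X$ which are compatible with all structure maps and with the maps between the various rings $B$. The series $\gamma_k^*(g)$ is primitive, since one of its coefficients is a unit.

Choose an ideal $\mathfrak b\subseteq A$ which contains a power of $g$ and whose blow-up dominates $Y$. Then $\mathfrak bB_k[[t]]$ is admissible, so $\gamma_k$ lifts to $Z(B_k)\to Y$. A lift is unique on each admissible blow-up, because $Y$ is separated and $g$ is a nonzerodivisor there. Hence all these lifts are compatible. Using the Godement resolution on $Y$ and Theorem \ref{thm:retraction}, we obtain strictly compatible maps of complexes
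\begin{equation}\label{eq:zigzag}
\RG(Y,\cO_Y)\longrightarrow\mathcal P(B_k)\longrightarrow\mathcal I(B_k)\xleftarrow{\ \sim\ }B_k[[t]] .
\end{equation}
Totalizing over $\sigma$ and $k$ gives a map $\RG(Y,\cO_Y)\to\Tot B_{\sigma,k}[[t]]$ in the derived category.

The cosimplicial maps respect the ideals $(t,a_1,\dots,a_k)$. The quotients by these ideals are the rings $B\otimes\cO(G)^{\otimes k}$, which form the standard complex computing $\RG(G,B)$. Together with (\ref{eq:restriction}), this gives
$$\theta:\RG(Y,\cO_Y)\to\Tot B_{\sigma,k}[[t]]\to\RG(G,C)\to\cT(C).$$

\medskip
\noindent\emph{Step 3. The composite of $\theta$ with $\cT(C)\to\cT(C')$ is the map of Step 1.}

By naturality, this composite is the result of Step 2 for the rings $B'_\sigma$. For these rings the universal arc already lies in $Y_\sigma$. By uniqueness, the lift is then the composite
$$Z(B'_{\sigma,k})\to\Spec B'_{\sigma,k}[[t]]\to Y_\sigma\subseteq Y .$$
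So the totalization of (\ref{eq:zigzag}) is induced by the maps $\cO(Y_\sigma)\to B'_{\sigma,k}[[t]]$, $h\mapsto\sum_jh^{(j)}t^j$. Modulo $(t,a_1,\dots,a_k)$ these become $h\mapsto h^{(0)}$, as required.

\medskip
By Steps 1 and 3, the identity of $H^i(Y,\cO_Y)$ factors through the natural map $H^i(X,\cO_X)\to H^i(Y,\cO_Y)$. Hence $H^i(Y,\cO_Y)=0$ for $i>0$, and the injection $A\to H^0(Y,\cO_Y)$ is surjective.
\end{proof}

\begin{thm}\label{thm:Frational}
\begin{enumerate}
\item[(a)] Let $\pi:Y\to X$ be a proper birational morphism of $F$-rational lci schemes. Then $\Rpi\cO_Y=\cO_X$ and $\Rpi\omega_Y=\omega_X$.
\item[(b)] Let $(A,\mathfrak m)$ be a local chart such that $H^{\dim A}_{\mathfrak m}(A)$ has no nonzero proper submodule stable under Frobenius. Then $H^i(Y,\cO_Y)=H^i(Y,\omega_Y)=0$ for all $i>0$ and every resolution $Y\to\Spec A$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) The question is local on $X$. We may assume that $X$ is affine, and choose $g\neq0$ such that $\pi$ is an isomorphism over $D(g)$. After shrinking $X$, Proposition \ref{prop:Frational} supplies the hypotheses of Theorem \ref{thm:main}. This gives the first equality. The second follows by Grothendieck duality, since $X$ and $Y$ are Gorenstein.

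(b) The ring $A$ is $F$-rational by Theorem 2.6 in \cite{Smith}, so (a) applies.
\end{proof}

Taking $X$ and $Y$ regular in (a), we recover the $F$-finite case of the theorem of Chatzistamatiou and R\"ulling, which we have not used.

\section{Examples}

In this section $\mathbb K$ is a perfect field of characteristic $p$.

\begin{ex}
Let $R=\mathbb K[[x_1,\dots,x_n]]$ and $u=x_1\cdots x_{n-1}+v$, with $v\in(x_1^p,\dots,x_n^p)$. Put $A=R/uR$ and assume that $A[1/x_n]$ is regular. Then $x_nu^{p-1}\notin(x_1^p,\dots,x_n^p)$, so $A$ is strongly $F$-regular (cf.~Theorem 3.3 in \cite{HH89}). By Theorem \ref{thm:Frational}, every resolution of $\Spec A$ has no higher cohomology. No condition is placed on the initial form of $v$. For instance, the tangent cone of $A$ may be non-reduced.
\end{ex}

\begin{ex}
Let $u\in\mathbb K[x_1,x_2,x_3]$ define an ordinary elliptic curve, and put $A=\mathbb K[x_1,x_2,x_3]/(u)$. The proof of Proposition \ref{prop:Frational}, with $h=u^{p-1}$, gives the inequality of Definition \ref{def:controlled} for $\ell=0$. So the conclusions of Theorem \ref{thm:diagonal}(a) and (b) hold for $A$. However, for $m+1=3\ell$, the prime generated by the $x_i^{(j)}$ with $j<\ell$ has height $m+1$ and contains all the $u^{(j)}$. So $(A,x_1)$ is not controlled. The blow-up of the origin has $H^1(Y,\cO_Y)\ne0$, which shows that the term $\ell/\kappa$ cannot be omitted.
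\end{ex}

\section{The canonical case}\label{sec:canonical}

We now replace $F$-rationality by a condition on discrepancies. Let $X=\Spec A$ be a chart and put $d=n-c$. The differentials of the function field of $X$ form a space of dimension $d$, and the ideal $\mathfrak j\subseteq A$ of maximal minors of $(\partial u_s/\partial x_i)$ is nonzero. The module $\omega_X$ is generated by a rational $d$-form $\eta$. If the minor in the first $c$ columns is nonzero, then
\begin{equation}\label{eq:eta}
\eta=\pm\frac{dx_{c+1}\wedge\dots\wedge dx_n}{\det(\partial u_s/\partial x_i)_{s,i\le c}} ,
\end{equation}
and similarly for the other minors. For a resolution $Y\to X$ we have $\omega_Y=\Omega^d_Y$, and $K_{Y/X}$ is the divisor of $\eta$ on $Y$. For normal $X$, this divisor is effective if and only if $X$ has canonical singularities.

\begin{prop}\label{prop:canonical}
Let $\pi:Y\to X=\Spec A$ be a resolution with $K_{Y/X}\ge0$. Assume that $\pi$ is an isomorphism over $D(g)$, where $g\neq0$. Then $(A,g)$ is controlled.
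\end{prop}

\begin{proof}
Cover $Y$ by finitely many affine open sets having $p$-bases. Choose $q>1$ so that $\Phi_q(g\cO)=\cO$ on each of them. Let $\mathfrak p$ be a minimal prime of the ideal generated by the elements listed in Definition \ref{def:controlled}, and put $\nu=\height\mathfrak p-c(m+1)$. We shall show that $\ell\le(q-1)\nu$.

The prime $\mathfrak p$ is homogeneous, so $V(\mathfrak p)$ contains the constant jet at the point $\mathfrak p\cap R$ of $X$. Choose an injective map $A\to k[[t]]$ centred at this point, for some field $k$, by completing a discrete valuation. (If the point is generic, take the constant arc.) Substituting $t^{m+1}$ for $t$, we get an arc $\gamma_0$ of $X$ whose $m$-jet lies in $V(\mathfrak p)$. Let $b$ be an integer bounding the orders of $g$ and $\mathfrak j$ along $\gamma_0$. Choose $M\ge m$ so large that
$$M':=M+1-2b>\max(\nu+b,0).$$

Consider the ideal of $J_MR$ generated by $\mathfrak p$ and the $u_s^{(j)}$ with $m<j\le M$. Let $\mathfrak q$ be a minimal prime of this ideal such that $V(\mathfrak q)$ contains the $M$-jet of $\gamma_0$. Then $\height\mathfrak q\le\nu+c(M+1)$. Let $L$ be the residue field of $\mathfrak q$. Along $\gamma_{\mathfrak q}$, each $u_s$ has order greater than $M$, the element $g$ has order between $\ell$ and $b$, and $\mathfrak j$ has some order $\epsilon\le b$. By Newton's method there is an arc $\gamma:A\to L[[t]]$ with $\gamma\equiv\gamma_{\mathfrak q}$ modulo $t^{M+1-b}$. The orders of $g$ and $\mathfrak j$ along $\gamma$ are the same as along $\gamma_{\mathfrak q}$.

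Let $T\subseteq L[[t]]^n$ be the kernel of the matrix $\gamma(\partial u_s/\partial x_i)$. It is a direct summand of rank $d$, and it contains the vectors $\partial_\lambda\gamma(x)$. Let $T_M$ be the kernel of $\gamma_{\mathfrak q}(\partial u_s/\partial x_i)$ on $(L[t]/(t^{M+1}))^n$, which contains the vectors $\partial_\lambda\gamma_{\mathfrak q}(x)$.

The two matrices agree modulo $t^{M+1-b}$, and for each of them the orders of the elementary divisors add up to $\epsilon$. The Smith normal form now shows that $\dim_LT_M=d(M+1)+\epsilon$, and that the image of $T_M$ modulo $t^{M'}$ is $T/t^{M'}T$.

By Lemma \ref{lem:basic}(b), the $\partial_\lambda\gamma_{\mathfrak q}(x)$ span a subspace of dimension at least $d(M+1)-\nu$. Hence the $\partial_\lambda\gamma(x)$ span a subspace of codimension at most $\nu+\epsilon$ in $T/t^{M'}T$. By Lemma \ref{lem:basic}(c), we may assume that those with $\lambda=1,\dots,d$ have a determinant of order at most $\nu+\epsilon$ with respect to a basis of $T$.

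Order the variables so that the denominator in (\ref{eq:eta}) has order $\epsilon$ along $\gamma$. By Cramer's rule, the last $d$ coordinates identify $T$ with $L[[t]]^d$. Therefore
$$\ord\,(\gamma^*\eta)(\partial_1,\dots,\partial_d)\le\nu .$$

Since $\gamma(g)\ne0$, the arc $\gamma$ lifts to an arc $\widetilde\gamma$ of $Y$. This lift lies in one of the chosen open sets, with $p$-basis $z_1,\dots,z_d$, say. There $\eta$ is a regular multiple of $dz_1\wedge\dots\wedge dz_d$, because $K_{Y/X}\ge0$. It follows that $e(\widetilde\gamma)\le\nu$. Lemma \ref{lem:basic}(a) now gives $\ell\le\ord\widetilde\gamma(g)\le(q-1)\nu$.
\end{proof}

\begin{thm}\label{thm:canonical}
Let $X$ be a normal lci scheme and let $\pi:Y\to X$ be a resolution. The following are equivalent.
\begin{enumerate}
\item[(a)] $X$ has canonical singularities.
\item[(b)] $\pi_*\omega_Y=\omega_X$.
\item[(c)] $\Rpi\cO_Y=\cO_X$.
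\item[(d)] $\Rpi\omega_Y=\omega_X$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $X$ is the spectrum of a chart. Both (a) and (b) say that $\eta$ is regular on $Y$. Grothendieck duality shows that (c) and (d) are equivalent, and (d) implies (b). If (a) holds, then Proposition \ref{prop:canonical}, applied to $X$, and Proposition \ref{prop:Frational}, applied to $Y$, supply the hypotheses of Theorem \ref{thm:main}. So (c) holds.
\end{proof}

\begin{cor}
Let $\pi:Y\to X$ be a resolution of a normal lci scheme with canonical singularities.
\begin{enumerate}
\item[(a)] $H^i(X,W_k\cO_X)\cong H^i(Y,W_k\cO_Y)$ for all $i\ge0$ and $k\ge1$, where $W_k$ denotes Witt vectors of length $k$.
\item[(b)] Every geometric fibre of $\pi$ has the \'etale $\Fp$-cohomology of a point.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) follows from Theorem \ref{thm:canonical}(c) by induction on $k$. Part (b) follows from Theorem \ref{thm:canonical}(c), the Artin--Schreier sequence and proper base change.
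\end{proof}

\medskip
\noindent\emph{Correction.} In Step 1 of the proof of Theorem \ref{thm:main}, the unresolved reference for the quasi-isomorphism $\cO_Y\to\cT(\cO^\sharp)$ should read Theorem \ref{thm:diagonal}(b).

\end{document}
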